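# Tensor Products of Tempered Representations and Topological Centres for Hyperbolic Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the class of tempered unitary representations of a hyperbolic group $\Gamma$ and solve the decomposition problem for their tensor products. Apart from explicit summands induced from virtually cyclic subgroups, every such product embeds in a multiple of the regular representation. No irreducibility or integrability assumption is needed. The proof rests on a notion of sparse subsets of a shift space and on a covering theorem for large matrix coefficients. As a consequence, we determine the topological centre of the bidual of the Fourier algebra of $\Gamma$: it consists of the functionals on the group von Neumann algebra that are normal along every coset of every infinite cyclic subgroup. We also obtain a Wiener lemma for the reduced Fourier–Stieltjes algebra.

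## 1. Introduction

Decomposing tensor products is a basic task of representation theory. For a non-elementary hyperbolic group it cannot be approached through a list of irreducible representations, because the group is not of type I and even its tempered dual has no reasonable parametrization. In this paper we show that the problem nevertheless has a simple answer for all tempered representations.

Suppose, for instance, that $\Gamma$ is a non-elementary hyperbolic group with no nontrivial finite normal subgroup. We prove that any two nonzero separable tempered representations satisfy
$$\pi\otimes\rho\;\cong\;\lambda^{\oplus\infty}\ \oplus\ \bigoplus_{[E]}\operatorname{Ind}_E^\Gamma(\pi_E\otimes\rho_E).$$
Here $\lambda$ is the regular representation, $[E]$ runs over the conjugacy classes of maximal infinite virtually cyclic subgroups, and $\pi_E$ is the singular part of $\pi|_E$.

The existing method for such questions is integrability. If $\pi$ and $\rho$ have dense sets of vectors with coefficients in $\ell^4$, then the products of these coefficients lie in $\ell^2$, and $\pi\otimes\rho$ embeds in a multiple of $\lambda$. This covers the principal series of free groups [5]. Haagerup's inequality [8] gives no such bound for a general tempered representation, and Section 10 shows that none is available even when all the $\pi_E$ vanish. Products with only one tempered factor behave differently and can be irreducible [9, 15].

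The same question controls the topological centre of $A(\Gamma)^{**}$, where $A(\Gamma)$ is the Fourier algebra. Lau and Losert [12] proved that the centre equals $A(\Gamma)$ for amenable discrete groups. The work closest to ours is that of Losert [14]. He showed that the centre is strictly larger when $\Gamma$ contains a non-abelian free group, and that the radial part of the Fourier algebra of a free group is Arens regular; see [13] for a recent discussion. To our knowledge, no explicit description of the centre has been given even for free groups. We give one for every non-elementary hyperbolic group.

Our main tool is an $\ell^2$ estimate for product measures on a shift space, which holds after a set of small measure is removed. The contrast between periodic and aperiodic words behind it also underlies the product theorems of Razborov [16] and Safin [17]. We use boundary realizations as in [10] and geodesic normal forms as in [3].

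Section 2 introduces progressions of words and sparse sets, and Section 3 separates the periodic part of a tempered representation. The problem is stated in Section 4. Sections 5 and 6 prove the $\ell^2$ estimate, and Section 7 transfers it to hyperbolic groups. The main results are in Sections 8 and 9. Section 10 discusses their scope.

**Mathematical Notation.** Throughout, $\Gamma$ is a non-elementary hyperbolic group with boundary $\partial$. Representations are unitary, and measures are finite positive Borel measures. For two measures $\alpha,\beta$, the measure $\sqrt{\alpha\beta}$ is defined by taking the geometric mean of their densities with respect to any dominating measure. Its total mass $H(\alpha,\beta)$ is the infimum of $\sum_i\sqrt{\alpha(X_i)\beta(X_i)}$ over finite Borel partitions. The quantity $H$ is monotone, multiplicative on product measures, and invariant under injective Borel maps. The letter $c$ denotes absolute constants.

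**Remark 1.1.** The statements of Sections 2 and 3 are proved in the Appendix.

## 2. Progressions and Sparse Sets

Fix a finite alphabet $\mathsf A$. Let $\Omega^-$ and $\Omega^+$ be the spaces of left-infinite and right-infinite words, and let $Y=\Omega^-\times\Omega^+=\mathsf A^{\mathbb Z}$, with shift $(\sigma y)_i=y_{i+1}$. We write $y[i,j)=y_i\cdots y_{j-1}$ and $[g]=\{y\in Y: y[0,|g|)=g\}$. The notation $g\preceq g'$ means that $g$ is a prefix of $g'$. A nonempty word is *primitive* if it is not a proper power.

**Definition 2.1.** A *right progression* is a set $\{ba^k:k\ge0\}$, where $a$ is primitive and $b$ does not end with $a$. *Left progressions* are defined by reversing words. Positions $i_1<\dots<i_t$ in a word $y$ form a *chain* if all the words $y[i_s,i_{s+1})$ are powers of one word.

**Lemma 2.1.**

(i) *The positions in an interval $[t,t+|g|]$ at which $g$ occurs in a given word form a union of at most two chains.*

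(ii) *Every set $\{ba^k:k\geq 0\}$ with $a$ nonempty lies in a right progression. Two distinct right progressions share at most one word.*

(iii) *For each finite word $z$ there is at most one primitive $a$ with $a^2\preceq z\preceq a^\infty$.*

**Definition 2.2.** Let $F\subset Y$. A position $i$ of $y\in Y$ is *marked* if $\sigma^iy\in F$. The set $F$ is *$N$-sparse* if, in every $y\in Y$, every chain of marked positions has at most $N$ elements.

**Lemma 2.2.** *Let $F$ be $N$-sparse and let $\mathcal C$ be a left or right progression. For every $y\in Y$ there are at most $5N^2$ pairs of marked positions $i<j$ with $i\le0\le j$ and $y[i,j)\in\mathcal C$.*

## 3. The Class of Tempered Representations

A representation is *tempered* if it is weakly contained in $\lambda$. The coefficients of tempered representations form the Banach algebra $B_\lambda=C_r^*(\Gamma)^*$, a closed ideal of the Fourier–Stieltjes algebra $B(\Gamma)$. The coefficients of $\lambda$ form the closed ideal $A=A(\Gamma)$, whose dual is the group von Neumann algebra $VN$. Finitely supported functions are dense in $A$, and $\|u\|_A\le\|u\|_{\ell^2}$; see [4].

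A representation of a discrete group $G$ is *absolutely continuous* if it embeds in a multiple of the regular representation. Equivalently, all its coefficients lie in $A(G)$. This property passes to restrictions and induced representations, and it can be tested on a subgroup of finite index. The *singular part* of a representation is the orthogonal complement of its largest absolutely continuous subrepresentation. Intertwiners respect this splitting.

**Definition 3.1.** A representation of $\Gamma$ is *aperiodic* if its restriction to every infinite cyclic subgroup is absolutely continuous.

We use the following standard facts [2, 7]. Let $\mathcal E$ be the set of maximal infinite virtually cyclic subgroups of $\Gamma$.

- Every element $\gamma$ of infinite order lies in a unique $E\in\mathcal E$. The group $E$ is the stabilizer of the pair $\partial E$ of fixed points of $\gamma$, and $\langle\gamma\rangle$ acts freely and properly on $\partial\setminus\partial E$.
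- Each $E\in\mathcal E$ is its own normalizer. Distinct members of $\mathcal E$ have finite intersection and disjoint boundaries.
- Points outside $\bigcup_E\partial E$ have finite stabilizers. Every $\Gamma$-orbit is dense in the uncountable space $\partial$.

A *covariant representation* is a representation $\pi$ on a space $\mathcal K$ together with a projection-valued measure $P$ on $\partial$ such that $\pi(\gamma)P(X)\pi(\gamma)^{-1}=P(\gamma X)$. Every tempered representation embeds in a covariant one, because states of $C_r^*(\Gamma)$ extend to $C(\part\ial)\rtimes_r\Gamma$; see [10].

For a representation $\pi$ on $\mathcal H$, let $\mathcal H_E$ be the space of the singular part $\pi_E$ of $\pi|_E$.

**Proposition 3.1.**

(i) *In a covariant representation, $\mathcal K_E\subset P(\partial E)\mathcal K$.*

(ii) *If $\pi$ is tempered, the spaces $\mathcal H_E$, $E\in\mathcal E$, are pairwise orthogonal, and*
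$$\pi\cong\pi_0\oplus\bigoplus_{[E]}\operatorname{Ind}_E^\Gamma\pi_E$$
*with $\pi_0$ aperiodic.*

## 4. Problem Formulation

Take unit vectors $\xi,\eta$ in two covariant representations $(\pi,P)$ and $(\rho,P')$. Let $\mu=\langle P(\cdot)\xi,\xi\rangle$ and $\nu=\langle P'(\cdot)\eta,\eta\rangle$ be their spectral measures. For a Borel set $F\subset\partial\times\partial$, put
$$\zeta_F=(P\otimes P')(F)(\xi\otimes\eta),\qquad m_F=(\mu\times\nu)|_F .$$
The spectral measure of $\zeta_F$ is $m_F$. Applying the Cauchy–Schwarz inequality on each cell of a finite partition gives
$$|\langle(\pi\otimes\rho)(\gamma)\zeta_F,\zeta_F\rangle|\le H(m_F,\gamma m_F).\tag{1}$$

*The Problem:* Decompose $\pi\otimes\rho$ for arbitrary tempered $\pi$ and $\rho$, and determine the topological centre of $A^{**}$.

By Proposition 3.1, the essential case is that of a non-atomic $\mu$. We will find a set $F$ of almost full measure for which the right side of (1) is square summable. The difficulty is that $\mu$ may have dimension zero and may concentrate near periodic points at infinitely many scales.

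## 5. Large Coefficients and Their Covering by Progressions

Let $\nu$ be a measure on $\Omega^+$ of mass at most one. For a finite word $g$, let $g\nu$ be the image of $\nu$ under $R\mapsto gR$, and put $h_\nu(g)=H(g\nu,\nu)$. For a measure $\mu$ on $\Omega^-$, define $h_\mu$ in the same way using $L\mapsto Lg$.

**Theorem 5.1.** *Let $\mathcal G$ be a set of $K<2^r$ words, at most $n$ of which lie in any one right progression. Then*
$$\sum_{g\in\mathcal G}h_\nu(g)\le\sqrt{2nK}\;r^{3/2}.$$

*Proof.* Put $\theta=\sum_g(2|\mathsf A|)^{-|g|}g\nu$, the sum being over all finite words. Then $g\theta\ll\theta$ for every $g$. Define isometries of $L^2(\theta)$ by
$$(S_gf)(gR)=f(R)\Big(\frac{d(g\theta)}{d\theta}(gR)\Big)^{1/2},\qquad S_gf=0\ \text{ off }g\Omega^+ .$$
They satisfy $S_{gg'}=S_gS_{g'}$, and $S_g^*S_{g'}=0$ when neither word is a prefix of the other. Also $h_\nu(g)=\langle S_gf,f\rangle$ for $f=(d\nu/d\theta)^{1/2}$. It therefore suffices to bound the norm of $T_{\mathcal G}=\sum_{g\in\mathcal G}S_g$.

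We first fix a word $v$ and put $P_v=S_vS_v^*$. Let $\mathcal P=\{g_i\}$ consist of the prefixes of $v$ that belong to $\mathcal G$, and write $v=g_is_i$. We claim that
$$\|P_vT_{\mathcal P}\|\le\sqrt{2nKr}.\tag{2}$$
Since $P_vT_{\mathcal P}=S_v\sum_iS_{s_i}^*$, we must estimate $\sum_iS_{s_i}$.

For $s_i\preceq\omega\in\Omega^+$, let $k_i(\omega)=\#\{j:s_i\preceq s_j\preceq\omega\}$. For fixed $\omega$ these are distinct integers in $[1,K]$, so their reciprocals sum to at most $r$. The Cauchy–Schwarz inequality and a change of variables give
$$\Big\|\sum_iS_{s_i}f\Big\|^2\le r\sum_i\int k_i\,|S_{s_i}f|^2d\theta
=r\int|f(R)|^2\sum_ik_i(s_iR)\,d\theta(R).$$
The last sum counts the pairs $(i,j)$ with $s_i\preceq s_j\preceq s_iR$. For such a pair, $s_j$ occurs in $vR$ at the position $|g_i|\in[\,|v|-|s_j|,|v|\,]$. For fixed $j$, Lemma 2.1 places the corresponding words $g_i$ in at most two right progressions. Hence there are at most $2nK$ pairs, and (2) follows.

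We now prove $\|T_{\mathcal G}\|\le\sqrt{2nK}\,r^{3/2}$ by induction on $r$. The case $K=0$ is trivial. Otherwise, choose a longest word $v$ that is a prefix of more than $K/2$ elements of $\mathcal G$. Let $\mathcal G_0$ consist of the elements that do not begin with $v$. For each letter $a$, let $\mathcal G_a$ consist of those that begin with $va$. These sets are disjoint, and each has at most $K/2<2^{r-1}$ elements. Moreover,
$$T_{\mathcal G}=\Big((1-P_v)T_{\mathcal G_0}+\sum_{a\in\mathsf A}T_{\mathcal G_a}\Big)+P_vT_{\mathcal P}.$$
The operators inside the parentheses have mutually orthogonal ranges. By induction, their sum has norm at most $\sqrt{2nK}\,(r-1)^{3/2}$. Adding (2) and using $(r-1)^{3/2}+r^{1/2}\le r^{3/2}$ completes the proof. ∎

**Corollary 5.1.** *For $0<\varepsilon\le1$, the set $\mathcal W=\{g:h_\nu(g)\ge\varepsilon\}$ is covered by at most $c\,\varepsilon^{-5/2}$ right progressions. The same holds for $h_\mu$ and left progressions when $\mu$ has mass at most one.*

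*Proof.* Choose a positive integer $Q\le c\,\varepsilon^{-9/4}$ such that $Q\ge2\varepsilon^{-2}(\log_2(8Q^2))^3$. By Theorem 5.1, every subset of $\mathcal W$ with $K\le3Q^2+1$ elements has at least $K/Q$ elements in one right progression.

Consequently, a subset of $\mathcal W$ with at most $3Q$ elements in each progression has at most $3Q^2$ elements. Let $\mathcal G$ be a maximal such subset. Every word of $\mathcal W\setminus\mathcal G$ lies in a progression containing exactly $3Q$ elements of $\mathcal G$. There are fewer than $2Q$ such progressions. Indeed, by Lemma 2.1(ii), any $2Q$ of them would cover at least $6Q^2-\binom{2Q}2>3Q^2$ elements of $\mathcal G$.

To cover $\mathcal G$ itself, repeatedly remove a progression containing at least a fraction $1/Q$ of the remaining words. This takes at most $1+Q\log(3Q^2)$ steps. The total number of progressions is at most $c\,\varepsilon^{-5/2}$. Reversing words gives the last assertion. ∎

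## 6. Square Summability Through Sparse Sets

In this section $\mu$ and $\nu$ are measures of mass at most one on $\Omega^-$ and $\Omega^+$, and $m=\mu\times\nu$. For a Borel set $F\subset Y$, define
$$m_l(X)=m(F\cap\sigma^lX),\qquad h_F(g)=\sqrt{m_0\,m_{|g|}}\,([g]).$$
Since $\sigma^{|g|}(L,gR)=(Lg,R)$, we have
$$h_F(g)\le h_Y(g)=h_\mu(g)\,h_\nu(g).\tag{3}$$

The first lemma shows that a product measure is almost carried by a sparse set.

**Lemma 6.1.** *Suppose that $\mu$ is non-atomic and $\varepsilon>0$. There is $N=N(\mu,\varepsilon)$ such that, for every $\nu$, some $N$-sparse Borel set $F$ satisfies $m(Y\setminus F)\le\varepsilon$.*

*Proof.* For a primitive word $a$, let $j_a(R)=\sup\{k:a^k\preceq R\}$ and $\nu_{a,k}=\nu\{j_a=k\}$. Choose $k_a^+$ maximizing $\nu_{a,k}$ over $2\le k<\infty$, and put
$$V_a=\{R:j_a(R)\notin\{0,1,k_a^+\}\}.$$
In the following sums, indices range over the finite integers that are at least $2$. By the choice of $k_a^+$,
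$$\Big(\sum_{k\ne k_a^+}\nu_{a,k}\Big)^2\le\sum_{k\ne k'}\nu_{a,k}\,\nu_{a,k'}.\tag{4}$$

If $2\le j_a(R)<j_a(R')$, the longest common prefix $z$ of $R$ and $R'$ satisfies $a^2\preceq z\preceq a^\infty$. By Lemma 2.1(iii), the pair $(R,R')$ determines $a$. Thus the right sides of (4) sum over $a$ to at most one. The points $a^\infty$ are distinct, so the squares of their masses also sum to at most one. Therefore
$$\sum_a\nu(V_a)^2\le4.$$
Define $j_a(L)$, $k_a^-$ and $U_a\subset\Omega^-$ in the same way, using suffixes and the measure $\mu$. Then $\sum_a\mu(U_a)^2\le4$.

Choose $N_1$ and then $N\ge6$ such that
$$\sum_{|a|>N_1}\mu(U_a)^2\le\frac{\varepsilon^2}{16},\qquad\sum_{|a|\le N_1}\mu\{j_a\ge N\}\le\frac\varepsilon2 .$$
The second choice is possible because $\mu$ has no atoms. Neither choice depends on $\nu$. Let
$$F=Y\setminus\Big(\bigcup_{|a|>N_1}U_a\times V_a\ \cup\bigcup_{|a|\le N_1}\{j_a\ge N\}\times\Omega^+\Big).$$
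The Cauchy–Schwarz inequality gives $m(Y\setminus F)\le\varepsilon$.

Consider a chain of marked positions separated by powers of a primitive word $a$. Write $(L,R)$ for the word seen from a position of the chain. Along the chain, $j_a(L)$ takes each finite value at most once, and so does $j_a(R)$. If $|a|\le N_1$, then $j_a(L)<N$ at each position, so the chain has at most $N$ elements. If $|a|>N_1$, each position has $j_a(L)\in\{0,1,k_a^-\}$ or $j_a(R)\in\{0,1,k_a^+\}$, so the chain has at most six elements. ∎

**Lemma 6.2.** *Let $F$ be an $N$-sparse Borel set. If a set $\mathcal W$ of nonempty words is covered by $t$ left or right progressions, then*
$$\sum_{g\in\mathcal W}h_F(g)\le4N^{4/3}t^{2/3}.$$

*Proof.* Partition $\mathcal W$ into sets $\mathcal C_1,\dots,\mathcal C_t$, each contained in a progression. Let $f_l$ be the density of $m_l$ with respect to a measure dominating all the $m_l$; integrals below refer to that measure. Put
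$$s_n=f_0+\dots+f_n,\qquad X_g=[g]\cap F\cap\sigma^{-|g|}F\cap\{f_0>0\}.$$
Then $h_F(g)=\int_{X_g}(f_0f_{|g|})^{1/2}$.

By Lemma 2.2, each point of $Y$ lies in at most $5N^2$ of the sets $\sigma^lX_g$ with $g\in\mathcal C_i$ and $0\le l\le|g|$. Hence
$$\sum_{g\in\mathcal C_i}\int_{X_g}s_{|g|}=\sum_{g\in\mathcal C_i}\sum_{l=0}^{|g|}m(F\cap\sigma^lX_g)\le5N^2 .$$
Hölder's inequality now gives
$$\Big(\sum_{g\in\mathcal C_i}h_F(g)\Big)^3\le25N^4\sum_{g\in\mathcal C_i}\int_{X_g}\frac{(f_0f_{|g|})^{3/2}}{s_{|g|}^2}.\tag{5}$$

The cylinders $[g]$ of a given length are disjoint. Wherever $f_0>0$,
$$\sum_{n\ge1}\frac{f_n^{3/2}}{s_n^2}\le\sum_{n\ge1}\frac{s_n-s_{n-1}}{s_n^{3/2}}\le\int_{f_0}^\infty s^{-3/2}\,ds=2f_0^{-1/2}.$$
The right sides of (5) therefore sum over $i$ to at most $50N^4\int f_0\le50N^4$. A second application of Hölder's inequality proves the lemma. ∎

**Theorem 6.1.** *Suppose that $\mu$ is non-atomic and $\varepsilon>0$. There is $n=n(\mu,\varepsilon)\geq 1$ such that, for every $\nu$, some Borel set $F$ satisfies*
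$$m(Y\setminus F)\le\varepsilon,\qquad\sum_{|g|\ge n}h_F(g)^2\le\varepsilon .$$

*Proof.* Take $N$ and $F$ from Lemma 6.1. For $j\ge1$, let $\mathcal W_j$ consist of the nonempty words with
$$2^{-j}<\max\{h_\mu(g),h_\nu(g)\}\le2^{1-j}.$$
By Corollary 5.1, this set is covered by $c\,2^{5j/2}$ progressions. Lemma 6.2 gives
$$\sum_{g\in\mathcal W_j}h_F(g)\le cN^{4/3}2^{5j/3}.$$

Put $\delta_n=\max_{|g|=n}\mu(\Omega^-g)^{1/2}$. Since $\Omega^-$ is compact and $\mu$ is non-atomic, $\delta_n\to0$. For $g\in\mathcal W_j$ with $|g|\ge n$, inequality (3) yields
$$h_F(g)\le\min\{4^{1-j},\delta_n\}\le4\cdot2^{-11j/6}\,\delta_n^{1/12}.$$
Consequently,
$$\sum_{|g|\ge n}h_F(g)^2\le cN^{4/3}\delta_n^{1/12}\sum_{j\ge1}2^{-j/6}.$$
The right side is independent of $\nu$ and tends to zero as $n\to\infty$. ∎

## 7. Product Measures over Hyperbolic Groups

We return to probability measures $\mu,\nu$ on $\partial$, and write $m=\mu\times\nu$ and $m_F=m|_F$.

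**Theorem 7.1.** *Suppose that $\mu$ is non-atomic and $\varepsilon>0$. There is a finite set $S\subset\Gamma$ such that, for every $\nu$, some Borel set $F\subset\partial^2$ satisfies*
$$m(F)\ge1-\varepsilon,\qquad\sum_{\gamma\notin S}H(m_F,\gamma m_F)^2\le\varepsilon .$$

*Proof.* Let $\mathsf A$ be an ordered finite symmetric generating set. The *normal word* $w(\gamma)$ is the lexicographically first among the shortest words representing $\gamma$. Subwords of normal words are normal. Let $\Sigma^\pm\subset\Omega^\pm$ and $\Sigma\subset\Sigma^-\times\Sigma^+$ consist of the words all of whose finite subwords are normal.

These words label geodesic rays and lines based at the identity. We obtain continuous endpoint maps $\Pi^\pm:\Sigma^\pm\to\partial$ and $\Pi=(\Pi^-,\Pi^+):\Sigma\to\partial^2$. If $g=w(\gamma)$, then
$$\Pi(y)=\gamma\,\Pi(\sigma^{|g|}y)\qquad(y\in\Sigma\cap[g]).\tag{6}$$

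The fibres of $\Pi^\pm$ have uniformly bounded size. Indeed, geodesic rays from the identity to the same point stay uniformly close. Distinct normal rays occupy distinct vertices at all large times, by uniqueness of normal words.

Any two distinct boundary points are joined by an oriented geodesic line all of whose finite subwords are normal. To obtain one, take a limit of normal paths between vertices converging to the two points. We call such lines *normal*.

Fix a metric on $\partial$. Since $\mu$ is non-atomic, there is $r>0$ such that every ball of radius $r$ has $\mu$-measure at most $\varepsilon/2$. The compact set $Z$ of pairs at distance at least $r$ then has $m(Z)\ge1-\varepsilon/2$ for every $\nu$. Choose a finite set $D\subset\Gamma$ that meets every geodesic line with endpoints in $Z$.

For a finite-to-one Borel map $\Pi$ and a measure $\alpha$ on its target, define the lift
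$$\Pi^*\alpha(X)=\int\#(X\cap\Pi^{-1}z)\,d\alpha(z).$$
By the Lusin–Novikov theorem, the integrand is Borel and $\Pi$ maps Borel sets to Borel sets. Lifting commutes with geometric means, because it composes densities with $\Pi$. Put
$$\tilde\mu=(\Pi^-)^*\sum_{b\in D}b^{-1}\mu,\qquad\tilde\nu=(\Pi^+)^*\sum_{b\in D}b^{-1}\nu,\qquad\tilde m=\tilde\mu\times\tilde\nu .$$
Their masses are bounded independently of $\nu$, the measure $\tilde\mu$ is non-atomic, and $\tilde m\ge\Pi^*(b^{-1}m)$ for each $b\in D$.

After rescaling, Theorem 6.1 provides $n\geq 1$, independent of $\nu$, and a Borel set $\tilde F\subset Y$ with
$$\tilde m(Y\setminus\tilde F)\le\frac{\varepsilon}{2|D|},\qquad\sum_{|g|\ge n}h_{\tilde F}(g)^2\le\frac{\varepsilon}{4|D|^4},$$
where $h_{\tilde F}$ is formed from $\tilde m$. Define
$$F=Z\setminus\bigcup_{b\in D}b\,\Pi(\Sigma\setminus\tilde F).$$
Then $m(F)\ge1-\varepsilon$. By construction, the measures $\theta_b=\Pi^*(b^{-1}m_F)$ satisfy $\theta_b\le\tilde m|_{\tilde F}$ for all $b\in D$.

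Let $S$ be the finite set of $\gamma$ for which some $b^{-1}\gamma b'$, with $b,b'\in D$, has length less than $n$. Fix $\gamma\notin S$ and put $\kappa=\sqrt{m_F\cdot\gamma m_F}$. This measure is carried by $Z\cap\gamma Z$. A normal line with endpoints in that set passes through some $b\in D$ and some $\gamma b'\in\gamma D$, and these vertices are distinct.

If $b$ comes first, the pair of endpoints lies in $b\,\Pi(\Sigma\cap[g])$, where $g=w(b^{-1}\gamma b')$. By (6),
$$\Pi^*(b^{-1}\gamma m_F)(X)=\theta_{b'}(\sigma^{|g|}X)\qquad(X\subset\Sigma\cap[g]).$$
It follows that
$$\kappa\big(b\,\Pi(\Sigma\cap[g])\big)\le\Pi^*(b^{-1}\kappa)(\Sigma\cap[g])\le h_{\tilde F}(g).$$
If $\gamma b'$ comes first, translate by $\gamma^{-1}$ and apply the same estimate to $\gamma^{-1}$. Summing over both cases gives
$$H(m_F,\gamma m_F)\le\sum_{b,b'\in D}\Big(h_{\tilde F}\big(w(b^{-1}\gamma b')\big)+h_{\tilde F}\big(w(b'^{-1}\gamma^{-1}b)\big)\Big).$$
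In each of these $2|D|^2$ terms, the word depends injectively on $\gamma$ and has length at least $n$. Minkowski's inequality finishes the proof. ∎

## 8. Tensor Products over Hyperbolic Groups

Let $\mathcal Z$ be the set of $v\in B_\lambda$ for which $w\mapsto vw$ is a compact operator from $B_\lambda$ into $A$. This is a closed subspace. It contains the finitely supported functions, and hence it contains $A$. For $v\in\mathcal Z$, compactness gives
$$w_k\to w\text{ pointwise and }\sup_k\|w_k\|<\infty\quad\Longrightarrow\quad\|vw_k-vw\|_A\to0.\tag{7}$$

**Theorem 8.1.** *Every coefficient of an aperiodic tempered representation $\pi$ belongs to $\mathcal Z$. In particular, $\pi\otimes\rho$ is absolutely continuous for every tempered $\rho$.*

*Proof.* Embed $\pi$ in a covariant representation on $\mathcal K$. Let $\mathcal K_c$ be the subspace of vectors with non-atomic spectral measure. By Proposition 3.1(i), there is an invariant decomposition
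$$\mathcal K=\mathcal K_c\oplus\mathcal K'\oplus\bigoplus_{E\in\mathcal E}\mathcal K_E .$$
Here $\mathcal K'$ is the orthogonal sum of the spaces $P(\partial E)\mathcal K\ominus\mathcal K_E$ and the spaces $P(\{\omega\})\mathcal K$ for points $\omega$ with finite stabilizer. The group permutes these summands, and the stabilizer of each acts on it absolutely continuously. Thus $\mathcal K'$ is absolutely continuous, and its coefficients lie in $A\subset\mathcal Z$.

Since $\pi$ is aperiodic, its space is orthogonal to every $\mathcal K_E$. By polarization, it remains to treat the positive definite function $\phi$ of a unit vector $\xi\in\mathcal K_c$.

Let $\mu$ be the spectral measure of $\xi$, and take $S$ from Theorem 7.1. Let $\psi$ be any state of $C_r^*(\Gamma)$, realized by a unit vector $\eta$ in a covariant representation. Take the set $F$ given by Theorem 7.1 for the spectral measure of $\eta$, and let $u$ be the positive definite function of the vector $\zeta_F$ of Section 4.

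Since $\|\xi\otimes\eta-\zeta_F\|\le\sqrt\varepsilon$, we have $\|\phi\psi-u\|_{B(\Gamma)}\le2\sqrt\varepsilon$. By (1),
$$\|u-u1_S\|_{A}\le\|u1_{\Gamma\setminus S}\|_{\ell^2}\le\sqrt\varepsilon .$$
Hence every product $\phi\psi$ lies within $3\sqrt\varepsilon$ of the finite-dimensional space of functions supported in $S$. As $\varepsilon$ is arbitrary, these products form a relatively compact subset of $A$.

Every element of the unit ball of $B_\lambda$ is a combination of four states with coefficients of modulus at most one. Therefore multiplication by $\phi$ is compact from $B_\lambda$ into $A$. ∎

We can now state the decomposition theorem.

**Theorem 8.2.** *Let $\pi$ and $\rho$ be tempered representations of $\Gamma$. Then*
$$\pi\otimes\rho\cong\tau\oplus\bigoplus_{[E]}\operatorname{Ind}_E^\Gamma(\pi_E\otimes\rho_E),$$
*where $\tau$ is absolutely continuous. If $\Gamma$ has no nontrivial finite normal subgroup and $\pi,\rho$ are nonzero and separable, then $\tau\cong\lambda^{\oplus\infty}$.*

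*Proof.* Let $\mathcal H,\mathcal H'$ be the spaces of $\pi,\rho$. By Theorem 8.1, the subrepresentations $\pi_0\otimes\rho$ and $\pi\otimes\rho_0$ are absolutely continuous. The orthogonal complement of their span is $\bigoplus_{E,E'}\mathcal H_E\otimes\mathcal H'_{E'}$. A pair with $E\ne E'$ has finite stabilizer $E\cap E'$, so these terms are also absolutely continuous. The terms with $E=E'$ give the displayed induced representations.

Now suppose that $\Gamma$ has no nontrivial finite normal subgroup. Then $C_r^*(\Gamma)$ is simple and $VN$ is a II$_1$ factor [1]. It suffices to show that $\tau$ has infinite von Neumann dimension.

Assume first that $\pi_0\ne0$, and fix a unit vector $\xi$ in its space. Voiculescu's theorem [18] states that two faithful unital separable representations of a separable unital C*-algebra are approximately unitarily equivalent if their ranges contain no nonzero compact operator. It applies to $\rho$ and $\lambda^{\oplus d}$ for each $d\geq 1$. We therefore obtain unit vectors $\eta_1^{(k)},\dots,\eta_d^{(k)}$ such that
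$$\langle\rho(\gamma)\eta_j^{(k)},\eta_i^{(k)}\rangle\longrightarrow\delta_{ij}\,\delta_{\gamma,e}\qquad(k\to\infty).$$

The vectors $\zeta_i^{(k)}=\xi\otimes\eta_i^{(k)}$ define normal positive functionals
$$\omega_k\big((x_{ij})\big)=\sum_{i,j}\langle x_{ij}\zeta_j^{(k)},\zeta_i^{(k)}\rangle$$
on the $d\times d$ matrices over $VN$. By (7), $\omega_k$ converges in norm to the trace of total mass $d$. Thus the trace of the support of $\omega_k$ tends to $d$. That number is the dimension of the module generated by $\zeta_1^{(k)},\dots,\zeta_d^{(k)}$. Hence $\dim\tau\ge d$ for every $d$. The case $\rho_0\ne0$ is symmetric.

Finally, suppose that $\pi_0=\rho_0=0$. Choose $E,E'$ with $\mathcal H_E\neq 0$ and $\mathcal H'_{E'}\neq 0$. The conjugates of $E'$ form infinitely many $E$-orbits, because $\Gamma\cdot\partial E'$ is dense in $\partial$ while each $E$-orbit in $\partial$ has countable closure. Each orbit other than $\{E\}$ contributes to $\tau$ a nonzero representation induced from a finite subgroup $G\le E$. Its dimension is at least $1/|G|$. The finite subgroups of $E$ have bounded order, so again $\dim\tau=\infty$. ∎

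**Corollary 8.1.** *A tensor product of two tempered representations is absolutely continuous if and only if its restriction to every infinite cyclic subgroup is absolutely continuous.*

*Proof.* Necessity follows by restriction. Conversely, the condition makes every $\pi_E\otimes\rho_E$ absolutely continuous, and Theorem 8.2 applies. ∎

## 9. The Topological Centre and a Wiener Lemma

A *cyclic coset* is a set $C=x\langle\gamma\rangle$ with $\gamma$ of infinite order; we identify it with $\mathbb Z$. Since $\mathbb Z$ is amenable, extension by zero identifies $B(\mathbb Z)$ with the elements of $B_\lambda$ supported in $C$. In particular, $1_C\in B_\lambda$. Let $VN(C)\cong L^\infty(\mathbb T)$ be the weak\* closed span of $\lambda(C)$. For $v\in B_\lambda$, let $M_v:VN\to VN$ be the adjoint of multiplication by $v$ on $A$.

**Theorem 9.1.** *For $v\in B_\lambda$, the following are equivalent:*

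(i) *$v|_C\in A(\mathbb Z)$ for every cyclic coset $C$;*

(ii) *$v\in\mathcal Z$;*

(iii) *$M_v(VN)\subset C_r^*(\Gamma)$;*

(iv) *$vB_\lambda\subset A$.*

*When they hold,*
$$\langle w,M_vT\rangle=\langle vw,T\rangle\qquad(w\in B_\lambda,\ T\in VN).\tag{8}$$
*Furthermore, $\mathcal Z$ and the elements of $B_\lambda$ supported in a single cyclic coset together span a dense subspace of $B_\lambda$.*

*Proof.* Assume (i). By polar decomposition, we can write $v=\langle\pi(\cdot)\xi,\eta\rangle$ with $\pi$ tempered and both vectors cyclic. Every set $x\langle\gamma\rangle y$, with $\gamma$ of infinite order, is a cyclic coset. Thus the coefficients of $\pi|_{\langle\gamma\rangle}$ between two total sets of vectors lie in $A(\mathbb Z)$. Hence $\pi$ is aperiodic, and Theorem 8.1 gives (ii).

Assume (ii) and fix $T\in VN$. By (7), the functional $w\mapsto\langle vw,T\rangle$ is weak\* continuous on the unit ball of $B_\lambda$. It is therefore given by an element of $C_r^*(\Gamma)$. Testing on $A$ identifies this element with $M_vT$. This proves (iii) and (8).

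Assume (iii). Any $w\in B_\lambda$ is the weak\* limit of a bounded sequence $w_k\in A$, and then $(vw_k)$ is weakly Cauchy in $A$. Preduals of von Neumann algebras are weakly sequentially complete, so $vw\in A$. This is (iv). Taking $w=1_C$ shows that (iv) implies (i).

For the last assertion, use Proposition 3.1. The coefficients of $\pi_0$ lie in $\mathcal Z$. A coefficient between $\mathcal H_E$ and $\mathcal H_{E'}$ is supported in $\{g:gEg^{-1}=E'\}$. This set is empty or a coset of $E$, and a coset of $E$ is a finite disjoint union of cyclic cosets. ∎

The passage from central functionals to multipliers below is in the spirit of [14]. For $\Phi\in A^{**}=VN^*$, let $\hat\Phi\in B_\lambda$ be its restriction to $C_r^*(\Gamma)$. Since $M_uT\in C_r^*(\Gamma)$ for $u\in A$, the first Arens product is given by
$$(\Psi\,\square\,\Phi)(T)=\Psi(M_{\hat\Phi}T).\tag{9}$$
As $A$ is commutative, the topological centre of $A^{**}$ equals the algebraic centre for this product.

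**Theorem 9.2.** *A functional $\Phi\in VN^*$ belongs to the topological centre of $A^{**}$ if and only if its restriction to $VN(C)$ is weak\* continuous for every cyclic coset $C$.*

*Proof.* Put $v=\hat\Phi$, and suppose that $\Phi$ is central. If $\Psi$ vanishes on $C_r^*(\Gamma)$, then (9) gives
$$\Psi(M_vT)=(\Phi\,\square\,\Psi)(T)=0.$$
By the Hahn–Banach theorem, $v$ satisfies Theorem 9.1(iii). Now choose $\Psi$ with $\hat\Psi=1_C$. For $T\in VN(C)$, equations (9) and (8) give
$$\Phi(T)=\Phi(M_{1_C}T)=\Psi(M_vT)=\langle v1_C,T\rangle .$$
Since $v1_C\in A$, this is weak\* continuous in $T$.

Conversely, suppose that all these restrictions are weak\* continuous. Then $v$ satisfies Theorem 9.1(i). By (8) and (9), centrality amounts to the identity
$$\Phi(M_wT)=\langle vw,T\rangle\qquad(w\in B_\lambda,\ T\in VN).$$
If $w\in\mathcal Z$, this is (8) with $v$ and $w$ exchanged. If $w$ is supported in a cyclic coset $C$, then $M_wT\in VN(C)$. In that case both sides are weak\* continuous in $T$, and they agree on $\lambda(\Gamma)$. Both sides are also linear and norm continuous in $w$, so the density statement of Theorem 9.1 completes the proof. ∎

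Invertibility can be tested on the same cosets.

**Theorem 9.3.** *Let $u\in B_\lambda$. Then $1+u$ is invertible in $B(\Gamma)$ if and only if its restriction to every cyclic coset is invertible in $B(\mathbb Z)$.*

*Proof.* Necessity follows by restriction. For sufficiency, we show that $\chi(u)\ne-1$ for every character $\chi$ of $B_\lambda$.

We first claim that $\chi(1_C)=1$ for some cyclic coset $C$. Otherwise $\chi$ annihilates every element supported in a cyclic coset, and hence all of $A$. Since $v^2\in A$ for $v\in\mathcal Z$, it also annihilates $\mathcal Z$. Theorem 9.1 then forces $\chi=0$, a contradiction.

For this $C$, the hypothesis provides $w\in B_\lambda$ with $(1+u)w=1_C$. Therefore $(1+\chi(u))\chi(w)=1$. ∎

## 10. Discussion and Conclusion

### 10.1 Representations without Integrability

The following example shows that Theorem 8.1 reaches beyond the $\ell^p$ method. Let $\Gamma$ be free on $a,b$, and put $f_J=J^{-1}\sum_{0\le j<J}a^j$.

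For $g\notin\langle a\rangle$ we have $\|\lambda(f_J^*gf_J)\|\to0$ as $J\to\infty$. Otherwise an ultrapower of $\lambda$ would contain non-orthogonal vectors fixed by $a$ and by $gag^{-1}$, contrary to Proposition 3.1(ii).

Starting from $N_1=2$, define inductively
$$W_k=\{a^{n_1}b\cdots a^{n_k}b:1\le n_i\le N_i\},\qquad x_k=|W_k|^{-1/2}\sum_{w\in W_k}wf_{J_k},\qquad N_{k+1}=kJ_k .$$
Here $J_k\ge|W_k|^k$ is chosen so large that $\|\lambda(x_k)\|\le2$.

Let $\nu_k$ be the law of $a^{n_{k+1}}ba^{n_{k+2}}b\cdots$, where the $n_i$ are independent and uniform in $\{1,\dots,N_i\}$. Let $\pi$ be the Koopman representation of the quasi-invariant measure class generated by $\nu_0$. It is tempered by [11], and aperiodic by Proposition 3.1(i).

The unit vectors $\xi_k=\sqrt{d\nu_k}$ satisfy $\xi_0=|W_k|^{-1/2}\sum_{w\in W_k}\pi(w)\xi_k$. By positivity,
$$\langle\pi(x_k)\xi_k,\xi_0\rangle\ge\langle\pi(f_{J_k})\xi_k,\xi_k\rangle\ge1-1/k.$$
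Thus $\liminf_k\|\pi(x_k^*)\eta\|\ge1/2$ whenever $\|\eta-\xi_0\|\le1/4$. On the other hand, for $1\le p<\infty$ and its conjugate exponent $p'$,
$$\|x_kx_k^*\|_{\ell^{p'}}\le|W_k|\,J_k^{-1/p}\longrightarrow0.$$
By Hölder's inequality, no such $\eta$ has its positive definite function in $\ell^p$.

### 10.2 The Role of the Hypotheses

The second factor in Theorem 8.1 cannot be arbitrary. An irreducible principal series representation of a free group is aperiodic and singular, so the conclusion fails when $\rho$ is trivial.

The conclusion also fails for $\mathbb Z^2$. Length measure on a segment of irrational slope in $\mathbb T^2$ has an absolutely continuous image under every nontrivial character, but its convolution square is singular.

### 10.3 Larger Classes of Groups

Sections 5 and 6 concern only words and measures. Hyperbolicity enters through the finite-to-one coding of Section 7 and the description of boundary stabilizers. We do not know whether Theorems 8.2 and 9.2 extend to relatively hyperbolic groups with amenable peripheral subgroups, once those subgroups are added to the cyclic ones.

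## 11. Appendix

### 11.1 Proof of Lemma 2.1

We use the Fine–Wilf theorem [6]: a word of length at least $p+q$ with periods $p$ and $q$ has period $\gcd(p,q)$.

(i) We may assume that $g$ is nonempty. Let $p$ be its least period, and divide the interval into two halves. Two occurrences starting in the same half differ by some $d\le|g|/2$, and $d$ is a period of $g$. Since $p+d\le|g|$, it follows that $p$ divides $d$. The word between the two starting positions is therefore a power of the prefix of $g$ of length $p$.

(ii) For the first claim, replace $a$ by its primitive root and remove all terminal copies of that root from $b$. For the second, suppose that distinct words $g$ and $gs$ lie in a right progression $\{ba^k\}$. Then $a$ is the primitive root of $s$, and $b$ is obtained from $g$ by removing all terminal copies of $a$. Thus the two words determine the progression.

(iii) If $a$ and $a'$ both qualify, then $|z|\ge|a|+|a'|$. Hence $z$ has period $\gcd(|a|,|a'|)$, and primitivity gives $a=a'$. ∎

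### 11.2 Proof of Lemma 2.2

Sparsity is preserved by reversal, so we may take $\mathcal C=\{ba^k:k\ge0\}$. For a fixed start $i$, the admissible ends $j$ form a chain, so there are at most $N$ of them. It remains to show that there are at most $5N$ starts. Each start is of one of three kinds.

1. The word $b$ occurs at $i$, and $-|b|\le i\le0$. Lemma 2.1(i) allows at most $2N$ such marked positions.
2. The word $ba$ occurs at $i$, and $-|ba|\le i\le0$. Again there are at most $2N$.
3. We have $i<-|ba|$, and $y[i,0)$ consists of $b$ followed by a prefix of $a^\infty$ longer than $a$.

Let $i<i'$ be two starts of the third kind. The word $a$ occurs at position $i'+|b|$ inside $y[i+|b|,0)$. A primitive word occurs in $a^\infty$ only at multiples of its length, so $i'-i=t|a|$ for some $t\ge1$.

It follows that $b$ is a suffix of $ba^t$. By iteration, $b$ is a suffix of a power of $a$, and so $y[i,0)$ has period $|a|$. Every finite set of starts of the third kind is therefore a chain. Hence there are at most $N$ of them. ∎

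### 11.3 Proof of Proposition 3.1

(i) Choose $\gamma\in E$ of infinite order. The action of $\langle\gamma\rangle$ on $\partial\setminus\partial E$ has a Borel fundamental domain. Thus $\pi(\gamma)$ is a bilateral shift on the $E$-invariant space $P(\partial\setminus\partial E)\mathcal K$. Since $\langle\gamma\rangle$ has finite index in $E$, this space is absolutely continuous for $E$. It is therefore orthogonal to $\mathcal K_E$.

(ii) Embed $\mathcal H$ in a covariant representation on $\mathcal K$. Then $\mathcal H_E\subset\mathcal K_E\subset P(\partial E)\mathcal K$, and the sets $\partial E$ are disjoint. This proves orthogonality.

We have $\pi(g)\mathcal H_E=\mathcal H_{gEg^{-1}}$, and each $E$ is its own normalizer. Hence the sum of these spaces over a conjugacy class carries $\operatorname{Ind}_E^\Gamma\pi_E$. On the orthogonal complement of all the $\mathcal H_E$, every $E\in\mathcal E$ acts absolutely continuously, so this complement is aperiodic. ∎
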